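\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tm}{T_{\max}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jy}{\langle y\rangle}

\begin{document}

\title[Stable collapse in indirect chemotaxis]{Stable finite-time collapse in a three-dimensional chemotaxis model with immobile signal producers}
\author{Claude}
\date{Autonomous unpublished manuscript}
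\subjclass[2020]{35B44; 35C06; 35Q92; 92C17}
\keywords{chemotaxis; indirect signal production; finite-time blowup; self-similar collapse}

\begin{abstract}
We study the parabolic-parabolic-ODE chemotaxis system
\[
u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad v_t=\Delta v-v+w,\qquad w_t=u-w
\]
under Neumann boundary conditions. Its planar solutions are known to be global. We prove that in every smooth bounded domain of $\R^3$ there is an open set of initial data, subject to no symmetry and containing data of every mass, for which $u$ develops a Dirac mass in finite time $T$. The collapse is self-similar on the scale $T-t$, and $\|u(t)\|_\infty$ is of order $(T-t)^{-3}$. In a three-dimensional ball, every radial solution that blows up in finite time collapses in this way. In balls of dimension three and four, low energy forces radial solutions to blow up in finite time. The main ingredient is a self-similar solution of $-\Delta v_t=A(t)e^v$, whose stability against all perturbations we derive from maximum principles.
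\end{abstract}

\maketitle

\section{Introduction}

We study singularity formation in the chemotaxis system
\begin{equation}\label{sys}
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v),&x\in\Omega,\ t>0,\\
v_t=\Delta v-v+w,&x\in\Omega,\ t>0,\\
w_t=u-w,&x\in\Omega,\ t>0,\\
\partial_\nu u=\partial_\nu v=0,&x\in\partial\Omega,\ t>0,\\
(u,v,w)(\cdot,0)=(u_0,v_0,w_0),&x\in\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is a smooth bounded domain, mostly with $n=3$. Initial data are always assumed to satisfy
\begin{equation}\label{data}
0\le u_0\in C^0(\overline\Omega),\quad 0\le v_0\in C^2(\overline\Omega),\quad 0\le w_0\in C^1(\overline\Omega),\quad \partial_\nu v_0=0,\quad m:=\int_\Omega u_0>0.
\end{equation}
The system is a reduced form of the model in \cite{STP} for mass attacks of mountain pine beetles. Flying beetles $u$ follow a pheromone $v$. The pheromone is released only by nesting beetles $w$, which do not move. Lauren\c cot \cite{La} found the Lyapunov functional
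\[
\cF=\int_\Omega u\ln u-\int_\Omega uv+\frac12\int_\Omega\big(|\nabla v|^2+v^2+|\Delta v-v+w|^2\big).
\]

\subsection*{Finite-time blowup with mobile producers}
For the classical Keller--Segel system, Winkler \cite{Wi13} showed that radial solutions of low energy blow up in finite time in balls of dimension $n\ge3$. If the signal is produced by a second, diffusing population, so that $w_t=\Delta w-w+u$, then all solutions are bounded for $n\le3$ by the work of Fujie and Senba \cite{FS}. For that system Mao, Liu and Li proved radial finite-time blowup, first for $n\ge5$ \cite{MLL} and then for $n=4$ and supercritical mass \cite{MLL2}. They estimate $\int\!\!\int uv$ in terms of the energy and its dissipation. In \cite[Remark~1.3]{MLL} they point to \eqref{sys}, where $w$ and $v$ are much less regular, as a further problem.

\subsection*{Immobile producers}
In the plane, the delay in signal production rules out finite-time blowup. Tao and Winkler \cite{TW} discovered this for radial solutions of the J\"ager--Luckhaus simplification, in which the second equation reads $0=\Delta v+w-|\Omega|^{-1}\int_\Omega w$. Lauren\c cot \cite{La} proved it for \eqref{sys} in all planar domains. For $n\ge3$, radial solutions of the simplified system can be unbounded (Fuest, Lankeit and Tanaka \cite{FLT}) and can blow up in finite time (Jin and Li \cite{JL}). These proofs use comparison for the cumulative mass, which does not seem to be available for the other signal equations; see the discussion by Lauren\c cot and Walker \cite{LW}, who treat infinite-time blowup with critical nonlinear diffusion. To our knowledge, no solution of \eqref{sys} was known to blow up in finite time. Nor do we know of a nonradial blowup result or a blowup profile for its simplifications in three dimensions.

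\subsection*{Main ideas and results}
Suppose that $n=3$ and that an aggregate has width $\la\ll1$ and mass of order one. Then $u$ and $v$ relax within a time $\la^2$, whereas $w$ needs a time of order $\la$ to change. We therefore expect $u\approx A(t)e^v$, $-\Delta v\approx w$ and $w_t\approx u$. These reduced equations have solutions $w=\la^{-2}W(x/\la)$, $u=-\dot\la\la^{-3}U(x/\la)$, where
\begin{equation}\label{prof}
U=e^V,\qquad-\Delta V=W,\qquad 2W+y\cdot\nabla W=U\quad\text{in }\R^3,\qquad V(0)=0.
\end{equation}
By Lemma~\ref{l:prof}, \eqref{prof} has exactly one smooth radial solution. Its component $U$ decays like $|y|^{-\gamma}$ for some $\gamma>6$, so that $m_*:=\int_{\R^3}U<\infty$. An aggregate of mass $M$ should thus shrink at the constant speed $M/m_*$. Below, $u$ and $w$ are extended by zero outside $\Omega$.

\begin{definition}\label{def}
A solution of \eqref{sys} with $n=3$ \emph{collapses} at $(x_T,T)\in\Omega\times(0,\infty)$ with mass $M>0$ if its maximal existence time is $T$ and the following hold as $t\nearrow T$.
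\begin{enumerate}
\item[(a)] $u$ stays bounded outside each neighbourhood of $x_T$, and $u(t)\rightharpoonup M\delta_{x_T}+u_T$ in the sense of measures, with $u_T\in L^1(\Omega)$.
\item[(b)] With $\ell=M(T-t)/m_*$,
\[
\ell^3u(x_T+\ell\,\cdot\,,t)\to\frac M{m_*}U\quad\text{and}\quad\ell^2w(x_T+\ell\,\cdot\,,t)\to W\qquad\text{in }L^2(\R^3).
\]
\end{enumerate}
\end{definition}

By (b) and estimate \eqref{uinf} below, a collapsing solution satisfies
\[
C^{-1}(T-t)^{-3}\le\|u(t)\|_{L^\infty(\Omega)}\le C(T-t)^{-3}\quad\text{near }T.
\]
Our main result says that collapse occurs in every domain and survives large perturbations.

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^3$ be a smooth bounded domain, $x_0\in\Omega$ and $M_0,K>0$. There is $\la_*>0$ with the following property. If $\la_0\in(0,\la_*)$ and the data satisfy \eqref{data} and
\begin{equation}\label{hyp}
\begin{aligned}
\Big\|u_0-\frac{M_0}{m_*\la_0^3}U\Big(\frac{\cdot-x_0}{\la_0}\Big)\Big\|_{L^2(\Omega)}&+\Big\|w_0-\frac1{\la_0^2}W\Big(\frac{\cdot-x_0}{\la_0}\Big)\Big\|_{L^2(\Omega)}\\
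&+\|v_0\|_{L^3(\Omega)}+\|\Delta v_0+w_0\|_{L^3(\Omega)}\le K,
\end{aligned}
\end{equation}
then the solution of \eqref{sys} collapses at some $(x_T,T)$ with some mass $M$, and
\[
v(x,t)=-\gamma\ln\big(|x-x_T|+T-t\big)+O(1)\quad\text{in }\Omega\times(0,T).
\]
Moreover, $(x_T,M,T/\la_0)\to(x_0,M_0,m_*/M_0)$ as $\la_0\to0$, uniformly over such data.
\end{theorem}

Stable collapse can be triggered by a small change of arbitrary data.

\begin{theorem}\label{t:dense}
Let $\Omega\subset\R^3$ be a smooth bounded domain, $x_0\in\Omega$, $q\in(1,\frac32)$ and $\eta>0$. Within distance $\eta$ in $L^1\times W^{2,q}\times L^q$ of any datum obeying \eqref{data}, there is another one, with the same mass $m$, whose solution collapses at a point of $B_\eta(x_0)$. The same happens for all data obeying \eqref{data} that are close enough to the latter in $L^2\times W^{2,3}\times L^3$.
\end{theorem}

For radial solutions we obtain an energy criterion of the kind sought in \cite{MLL}, and we show that in three dimensions there is no other way to blow up in finite time.

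\begin{theorem}\label{t:energy}
Let $\Omega=B_R\subset\R^n$ with $n\in\{3,4\}$, and let $\tilde m>0$. There is $C_*=C_*(R,\tilde m)$ such that every radial solution of \eqref{sys} with $\int_\Omega(u_0+v_0+w_0)\le\tilde m$ and $\cF(0)<-C_*$ blows up no later than $t=2$. For each $m>0$ such data with mass $m$ exist if $\tilde m$ is large enough.
\end{theorem}

\begin{theorem}\label{t:class}
Let $\Omega=B_R\subset\R^3$. Every radial solution of \eqref{sys} that blows up in finite time collapses at the origin with some mass $M>0$.
\end{theorem}

\begin{remark}
The scaling of \eqref{sys} suggests the rate $(T-t)^{-2}$, so the collapse is of type~II. By Theorem~\ref{t:main} its mass is not quantized. Adding dummy variables gives finite-time blowup in cylinders $\Omega\times\Omega'$ of any dimension $n\ge4$. We make no claim about smooth domains with $n\ge5$, and we do not classify nonradial blowup.
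\end{remark}

\begin{remark}
We follow the general scheme of proving nonlinear stability of a self-similar solution through its linearized semigroup. For the parabolic-elliptic Keller--Segel system in $\R^3$, whose stable blowup creates no Dirac mass, this was done in \cite{GS,LZ}. Renormalization in discrete steps is borrowed from \cite{BK}, and Lemma~\ref{l:hardy} is a Hardy--Poincar\'e inequality in the spirit of \cite{BBDGV}. The new points are the profile \eqref{prof}, its mode stability, the weighted estimate that ties $u$ to $e^v$, and the time-integrated flux identity behind the radial results.
\end{remark}

Section~\ref{s:pre} collects basic estimates. Section~\ref{s:lin} treats the profile, and Section~\ref{s:rel} the relaxation of $u$. Theorems~\ref{t:main} and~\ref{t:dense} are proved in Section~\ref{s:col}. Sections~\ref{s:en} and~\ref{s:cl}, which do not use the stability analysis, contain the proofs of Theorems~\ref{t:energy} and~\ref{t:class}.

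\section{Preliminaries. Local existence and basic estimates}\label{s:pre}

We write $\|\cdot\|_q$ for the $L^q$ norm, $\jy=1+|y|$, and $f\asymp g$ if $C^{-1}g\le f\le Cg$. We use the standard smoothing estimates for the Neumann heat semigroup \cite[Lemma~1.3]{Wi10} and linear parabolic theory \cite{LSU}. The usual contraction argument in $C^0\times C^1\times C^0$, followed by Schauder estimates, gives the following; compare \cite{La}.

\begin{proposition}
Under \eqref{data}, problem \eqref{sys} has a unique maximal nonnegative classical solution. The functions $u,v,\nabla v,w,w_t$ are continuous on $\overline\Omega\times[0,\Tm)$, and $u,v\in C^{2,1}(\overline\Omega\times(0,\Tm))$. We have $u>0$ for $t>0$, and radial symmetry is preserved. If $\Tm<\infty$, then $u$ is unbounded.
\end{proposition}

Integrating the equations shows that $\|u(t)\|_1=m$ and that $\|v(t)\|_1$ and $\|w(t)\|_1$ are at most $m+\|v_0\|_1+\|w_0\|_1$. The signal equation is elliptic up to an error $\xi$ that is controlled by the mass alone.

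\begin{lemma}\label{l:basic}
Let $\xi:=v+v_t$ and $\xi_0:=\Delta v_0+w_0$. Then
\begin{equation}\label{xi}
-\Delta v=w-\xi,\qquad\xi(t)=e^{t(\Delta-1)}\xi_0+\int_0^te^{s(\Delta-1)}u(t-s)\dd s,
\end{equation}
and $\cF$ is nonincreasing. If $n=3$ and $1\le q<3$, then for all $t<\Tm$
\begin{gather}
\|\xi(t)\|_q+\|v(t)\|_q+\|v_t(t)\|_q\le C,\label{vt}\\
\|u(t)\|_\infty\le2\|u_0\|_\infty+C\Big(1+\sup_{s\le t}\|w(s)\|_2\Big)^6,\label{uinf}
\end{gather}
where $C$ depends only on $\Omega$, $q$ and a bound for $m+\|v_0\|_3+\|\xi_0\|_3$.
\end{lemma}

\begin{proof}
Differentiating $v(t)=e^{t(\Delta-1)}v_0+\int_0^te^{s(\Delta-1)}w(t-s)\dd s$ and using $w_t+w=u$ gives \eqref{xi}. Thus $\xi_t=\Delta\xi-\xi+u$. Testing this equation by $v_t$ and the first equation of \eqref{sys} by $\ln u-v$ gives the identity of \cite{La},
\[
\cF'=-\int_\Omega\big(u|\nabla(\ln u-v)|^2+|\nabla v_t|^2+2v_t^2\big).
\]
Let $n=3$. The bound $\|e^{s\Delta}\|_{L^1\to L^q}\le C(1+s^{-\frac32(1-\frac1q)})$ and the equation $v_t+v=\xi$ yield \eqref{vt}. Hence
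\[
G:=1+\sup_{s\le t}\|\nabla v(s)\|_6\le C\Big(1+\sup_{s\le t}\|w(s)\|_2\Big).
\]
Put $H=\sup_{s\le t}\|u(s)\|_\infty$. Duhamel's formula over time intervals of length at most $\theta\le1$ gives $H\le\|u_0\|_\infty+Cm\theta^{-3/2}+C\theta^{1/4}GH$. Taking for $\theta$ a small multiple of $G^{-4}$ proves \eqref{uinf}.
\end{proof}

\section{The self-similar profile and its linear stability}\label{s:lin}

In this section $r=|y|$, $\Gamma(y)=1/(4\pi|y|)$, and for $f\in L^2(\R^3)$ we set
\[
\cN f(y)=\int_{\R^3}\big(\Gamma(y-z)-\Gamma(z)\big)f(z)\dd z,\qquad\cL f=-2f-y\cdot\nabla f+U\cN f.
\]
Then $-\Delta\cN f=f$ and $\cN f(0)=0$. By the Cauchy--Schwarz inequality and scaling,
\begin{equation}\label{N}
|\cN f(y)-\cN f(y')|\le C|y-y'|^{1/2}\|f\|_2.
\end{equation}
Our aim is to show that translations are the only unstable directions of $\cL$.

\begin{proposition}\label{p:lin}
The operator $\cL$ generates a $C_0$-semigroup on $L^2(\R^3)$. There are $\sigma_0\in(0,\frac12)$ and $C_0>0$ such that for each real $f\in L^2(\R^3)$ some $b\in\R^3$ satisfies
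\[
|b|\le C_0\|f\|_2,\qquad\|e^{\tau\cL}f-e^\tau b\cdot\nabla W\|_2\le C_0e^{-\sigma_0\tau}\|f\|_2\quad\text{for all }\tau\ge0.
\]
\end{proposition}

\subsection{The profile}

\begin{lemma}\label{l:prof}
Problem \eqref{prof} has exactly one smooth radial solution. With $\zeta:=-rV'$ we have $\Delta\zeta=U$, $rU'=-\zeta U$ and
\begin{equation}\label{zeta}
\zeta=\int_0^r\rho\Big(1-\frac\rho r\Big)U\dd\rho,\qquad r^2\zeta'=\int_0^r\rho^2U\dd\rho,\qquad r^2W=(r\zeta)'=\int_0^r\rho U\dd\rho.
\end{equation}
Both $\zeta$ and $r^2W$ increase to $\gamma:=\int_0^\infty\rho U\dd\rho\in(6,\infty)$. Moreover $U\asymp\jy^{-\gamma}$, $|\nabla^kW|\le C\jy^{-2-k}$ and $|\nabla^kV|\le Cr^{-k}$ for $k=1,2$, and
\begin{equation}\label{q}
0<2\zeta-r\zeta'\le\tfrac12\zeta^2\quad\text{for }r>0.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Delta\zeta=2W+y\cdot\nabla W$, problem \eqref{prof} is equivalent to the first formula in \eqref{zeta} together with $U=\exp(-\int_0^r\zeta\dd\rho/\rho)$. This is a Volterra equation for $U$ with values in $[0,1]$, and it is Lipschitz on bounded intervals. So it has a unique global solution. Smoothness follows by iterating $\Delta\zeta=e^V$ and $V(y)=-\int_0^1\zeta(\theta y)\dd\theta/\theta$. The other formulas in \eqref{zeta} follow by differentiation.

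From $U<1$ for $r>0$ we get $\zeta<r^2/6$, hence $U>e^{-r^2/12}$ and $\gamma>6$. Thus $\zeta\ge5$ for large $r$, so $U=O(r^{-5})$ and $\gamma<\infty$. Now \eqref{zeta} gives $\gamma-\zeta=O(1/r)$, and the stated bounds follow. Finally,
\[
\Delta(2\zeta-r\zeta')=\zeta U\quad\text{and}\quad\Delta(\zeta^2/2)=\zeta U+\zeta'^2.
\]
Both functions are radial and vanish at the origin, which proves \eqref{q}.
\end{proof}

Note that $\cN W=V$ and $\cN\partial_iW=\partial_iV$. Differentiating \eqref{prof} therefore gives $\cL\partial_iW=\partial_iW$. We put $\mathcal Z=\operatorname{span}_{\mathbb C}\{\partial_1W,\partial_2W,\partial_3W\}$.

\subsection{Mode stability}

The next lemma provides the comparison function for the first spherical harmonic.

\begin{lemma}\label{l:J}
Let $P(r)=-\int_0^r\rho^3U'\dd\rho$ and
\[
J_1=\frac1{3r\zeta}\int_0^rP\dd\rho,\qquad J_2=\frac{r^2}{3\zeta}\int_r^\infty U\dd\rho.
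\]
Then $\epsilon:=J_1'-J_2'$ is continuous and positive on $[0,\infty)$.
\end{lemma}

\begin{proof}
The functions $\int_0^rP$ and $r\zeta$ vanish at $0$ together with their first derivatives. The quotient of their second derivatives is $r^2\zeta U/(rU)=r\zeta$, which increases. Two applications of the monotone form of l'H\^opital's rule give $J_1'\ge0$.

Put $q=2-r\zeta'/\zeta$, so that $q\le\zeta/2$ by \eqref{q}. The function $H=2rU/\zeta-\int_r^\infty U$ tends to zero at infinity, and $H'=(2q-\zeta-2)U/\zeta<0$. Thus $H>0$, and
\[
\frac{J_2'}{J_2}=\frac qr-\frac U{\int_r^\infty U}<\frac\zeta{2r}-\frac\zeta{2r}=0\quad\text{for }r>0.
\]
As $r^2/\zeta=6+O(r^2)$ is smooth, $J_1'(0)=0$ and $J_2'(0)=-2$.
\end{proof}

\begin{lemma}\label{l:mode}
Let $\operatorname{Re}\mu\ge0$ and $(\cL-\mu)f=g$ with $f\in L^2(\R^3)$ in the domain of $\cL$. Assume that $g=0$, or that $\mu=1$ and $g\in\mathcal Z$. Then $g=0$ and $f\in\mathcal Z$.
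\end{lemma}

\begin{proof}
Put $\phi=\cN f$ and $F=U\phi-g$. Inverting $\mu+2+y\cdot\nabla$ and using the scaling of $\cN$, we have
\begin{equation}\label{res}
f(y)=\int_0^1\theta^{\mu+1}F(\theta y)\dd\theta,\qquad\phi(y)=\int_0^1\theta^{\mu-1}(\cN F)(\theta y)\dd\theta.
\end{equation}
Hence $f$ and $\phi$ are smooth, by elliptic regularity. Since $|F|\le C\jy^{-3}$, we get $|f|\le C\jy^{-2}$.

We expand in spherical harmonics and keep the names $f,\phi$ for the coefficients of one harmonic of degree $l$. Only degree one contributes to $g$. For $l\ge1$,
\[
\phi=\cK_lf,\qquad\cK_lf(r):=\frac1{2l+1}\int_0^\infty\frac{\min\{r,\rho\}^l}{\max\{r,\rho\}^{l+1}}f(\rho)\rho^2\dd\rho.
\]
These kernels are positive and decrease with $l$. The decay of $f$ gives $|\phi|+r|\phi'|\le C$, and smoothness gives $\phi=O(r^l)$ at the origin.

\emph{Case $l=0$.} Here $\phi=-\int_0^r\rho(1-\rho/r)f\dd\rho$. By \eqref{res}, $\sup_{[0,r]}|f|\le r\int_0^r|f|\dd\rho$, so $f=0$.

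\emph{Case $l\ge2$.} The number $B=\sup|\phi|/\zeta$ is finite. Integrating by parts,
\[
\cK_2(U\zeta)=\cK_2(-rU')=r^{-3}\int_0^r\rho^4U\dd\rho.
\]
Thus \eqref{res} yields
\[
|\phi(r)|\le B\int_0^r\cK_2(U\zeta)\frac{\dd\rho}\rho=B\int_0^r\frac\rho3\Big(1-\frac{\rho^3}{r^3}\Big)U\dd\rho.
\]
Since $1-s^3<3(1-s)$ for $0\le s<1$, the quotient of the last integral by $\zeta(r)$ is less than $1$. It tends to $3/5$ at $0$ and to $1/3$ at infinity. Its supremum is therefore less than $1$, and $B=0$.

\emph{Case $l=1$.} The coefficient of $g$ is $-\beta W'$ for some $\beta\in\mathbb C$, and \eqref{res} gives
\[
\mu\phi+r\phi'=\cK_1(U\phi)-\beta\zeta/r.
\]
Write $\phi=\psi\zeta/r$ and $\chi=\psi'$. Then $\psi$ is smooth, $\chi$ is bounded and $U\phi=-U'\psi$. An integration by parts shows $\cK_1(-U')=\zeta'$. Therefore
\begin{equation}\label{psi}
\begin{aligned}
(\mu-1)\psi+r\psi'+\beta&=\frac r\zeta\big(\cK_1(-U'\psi)-\psi\,\cK_1(-U')\big)\\
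&=-\frac1{3r\zeta}\int_0^rP\chi\dd\rho+\frac{r^2}{3\zeta}\int_r^\infty U\chi\dd\rho.
\end{aligned}
\end{equation}
We differentiate and use $P+r^3U=3r^2\zeta'$ to obtain
\[
\mu\chi+r\chi'+\frac{r\zeta'}\zeta\chi=\mathcal T\chi:=-\Big(\frac1{3r\zeta}\Big)'\int_0^rP\chi\dd\rho+\Big(\frac{r^2}{3\zeta}\Big)'\int_r^\infty U\chi\dd\rho.
\]
By \eqref{q}, $\mathcal T$ has a nonnegative kernel, and $\mathcal T1=r\zeta'/\zeta-\epsilon$ with $\epsilon$ from Lemma~\ref{l:J}. Hence
\[
|\chi(r)|=\frac1{\zeta(r)}\Big|\int_0^r\Big(\frac\rho r\Big)^\mu\zeta\,\mathcal T\chi\,\frac{\dd\rho}\rho\Big|\le\|\chi\|_\infty\Big(1-\frac1{\zeta(r)}\int_0^r\zeta\epsilon\,\frac{\dd\rho}\rho\Big).
\]
The subtracted term has a positive infimum, because it tends to $\epsilon(0)/2$ at $0$ and $\zeta\le\gamma$. So $\chi=0$. Now \eqref{psi} reads $(\mu-1)\psi+\beta=0$, which forces $\beta=0$. Moreover $\phi$ is a multiple of $V'$, so $f$ is a multiple of $W'$.
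\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
The operator $-2-y\cdot\nabla$ generates the semigroup $f\mapsto e^{-2\tau}f(e^{-\tau}\cdot)$, of norm $e^{-\tau/2}$. The map $f\mapsto U\cN f$ is compact on $L^2$ by \eqref{N} and the decay of $U$. Compact perturbations preserve the essential growth bound \cite[Proposition~IV.2.12]{EN}, so that of $e^{\tau\cL}$ is negative. By \cite[Theorem~V.3.7]{EN}, the spectrum in $\operatorname{Re}\mu\ge0$ then consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace. By Lemma~\ref{l:mode}, the only such eigenvalue is $1$, and its generalized eigenspace is $\mathcal Z$. The projection onto $\mathcal Z$ equals $\lim_{\tau\to\infty}e^{-\tau}e^{\tau\cL}$ and is therefore real.
\end{proof}

\section{Relaxation of the cell density}\label{s:rel}

In this section and the next we assume the hypotheses of Theorem~\ref{t:main}. Constants may depend on $\Omega,x_0,M_0,K$, but not on $\la_0$ or on the particular data. We always take $\la\le\la_0$ with $\la_0$ small. In particular, \eqref{vt} and the $L^1$ bounds hold with uniform constants. We fix
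\[
\sigma=\min\Big\{\frac{\sigma_0}2,\frac18\Big\},\quad\alpha=\frac\sigma2,\quad p=\frac3{2-\alpha},\quad\kappa=\gamma-\frac52,\quad d=\frac14\operatorname{dist}(x_0,\partial\Omega).
\]
For $a\in B_d(x_0)$ we write
\[
r=|x-a|,\qquad y=\frac{x-a}\la,\qquad W_{\la,a}=\la^{-2}W(y),\qquad\phi=v-v(a,t)-V(y).
\]
Our goal is to control $u-Ae^v$ as long as
\begin{equation}\label{adm}
\|w(t)-W_{\la,a}\|_{L^p(\Omega)}\le K_1:=|\Omega|^{\frac1p-\frac12}K+1.
\end{equation}

\begin{lemma}\label{l:phi}
If \eqref{adm} holds, then $\|\phi\|_{C^\alpha(\overline\Omega)}+\|\nabla\phi\|_3\le C$ and $e^v\asymp(r+\la)^{-\gamma}$.
\end{lemma}

\begin{proof}
We have $-\Delta\phi=w-W_{\la,a}-\xi$ in $\Omega$ and $\phi(a)=0$. On $\partial\Omega$, $\partial_\nu\phi=-\partial_\nu[V(y)]$ is bounded in $C^1$ by Lemma~\ref{l:prof}. So \eqref{vt} and the $L^p$ theory of the Neumann problem bound $\phi$ in $W^{2,p}(\Omega)$, which embeds into $C^\alpha\cap W^{1,3}$. Hence $v+\gamma\ln(r+\la)$ has bounded oscillation. It is bounded because $\|v\|_1\le C$.
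\end{proof}

We use the weight $\omega=\max\{r,Y\la\}^{-\kappa}$, with $Y\ge1$ chosen in the next lemma.

\begin{lemma}\label{l:hardy}
There are $Y\ge1$, $\theta\in(0,1)$ and $C$ with the following property. Assume \eqref{adm}, let $G\in H^1(\Omega)$ satisfy $\int_\Omega e^v\sqrt\omega\,G=0$, and put $D=\int_\Omega e^v|\nabla G|^2$ and $E=\int_\Omega e^vG^2$. Then
\begin{equation}\label{hardy}
\frac{\kappa^2}4\int_{\Omega\cap\{r>Y\la\}}\frac{e^vG^2}{r^2}\le(1-\theta)D+CE,\qquad\|e^{v/2}G\|_6^2\le C(D+E).
\end{equation}
\end{lemma}

\begin{proof}
Constants are independent of $Y$ until it is chosen. Fix $Y_1\ge1$ with $\zeta(Y_1)\ge\gamma-\frac14$. Let $B=B_{r_0}(a)$ with $r_0<d$, and let $H\in H^1(B)$ vanish for $r\le Y_1\la$. We multiply the identity $\nabla_y\cdot(Uy/|y|^2)=(1-\zeta)U/|y|^2$ by $H^2$ and integrate over $B$. The boundary term has a favourable sign, so
\[
\Big(\gamma-\frac54\Big)\int_B\frac{U(y)H^2}{r^2}\le2\int_B\frac{U(y)|H||\nabla H|}r.
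\]
By Lemma~\ref{l:phi} we can fix $r_0$ so that $\phi$ has small oscillation on $B$. Then, with $\|\cdot\|$ denoting the norm of $L^2(B,e^v\dd x)$,
\begin{equation}\label{H}
\|H/r\|\le\frac2{\gamma-2}\|\nabla H\|.
\end{equation}
Let $\bar G$ be the mean of $G$ over $B_{2Y_1\la}(a)$. The Poincar\'e inequality on this ball, and \eqref{H} applied to $G-\bar G$ cut off near $a$, give $\|(G-\bar G)/(r+\la)\|\le CD^{1/2}$. The weight $\sqrt\omega$ is maximal on $B_\la(a)$. So the constraint on $G$ and the inequality $\gamma>5$ yield
\[
\la^{3-\gamma}|\bar G|\le C\int_Be^v|G-\bar G|+C\int_{\Omega\setminus B}e^v|G|\le C\la^{\frac{5-\gamma}2}D^{\frac12}+CE^{\frac12}.
\]
Since $\int_\Omega e^v(r+\la)^{-2}\le C\la^{1-\gamma}$, we conclude that
\begin{equation}\label{HP}
\int_\Omega\frac{e^vG^2}{(r+\la)^2}\le C(D+E).
\end{equation}
Thus $\|(r+\la)^{-\gamma/2}G\|_{H^1(\Omega)}^2\le C(D+E)$, and the Sobolev inequality gives the second estimate in \eqref{hardy}.

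For $Y>Y_1$, let $\varphi$ be the function $\ln(r/(Y_1\la))/\ln(Y/Y_1)$, truncated to $[0,1]$. Applying \eqref{H} to $\varphi G$ and using \eqref{HP}, we find
\[
\frac\kappa2\|\varphi G/r\|\le\frac\kappa{\gamma-2}D^{\frac12}+\frac C{\ln(Y/Y_1)}(D+E)^{\frac12}.
\]
As $\kappa<\gamma-2$ and $r\ge r_0$ outside $B$, the first estimate follows for large $Y$.
\end{proof}

We now define
\begin{equation}\label{AE}
A=\frac{\int_\Omega u\omega}{\int_\Omega e^v\omega},\qquad\tilde u=u-Ae^v,\qquad E=\int_\Omega\tilde u^2e^{-v}\omega,\qquad c=\la^3Ae^{v(a,t)}.
\end{equation}
This choice of $A$ minimizes $E$. Under \eqref{adm}, Lemma~\ref{l:phi} shows that
\begin{equation}\label{size}
A\le C\la^{\gamma-3},\quad c\le C,\quad Ae^v=c\la^{-3}U(y)e^\phi,\quad E\asymp\int_\Omega\tilde u^2(r+\la)^{5/2}.
\end{equation}

\begin{lemma}\label{l:E}
Let $a$ be fixed and let $\dot\la=-c$ on a time interval where \eqref{adm} holds. Then $E'\le CE+C\la^{-3/4}$ almost everywhere on this interval.
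\end{lemma}

\begin{proof}
Put $z=ue^{-v}$, $G=(z-A)\sqrt\omega$ and $F=e^{v/2}G$. Then $u_t=\nabla\cdot(e^v\nabla z)$ and $\partial_\nu z=0$. Also $\int_\Omega e^v\sqrt\omega\,G=0$, so the term containing $\dot A$ drops out of $E'$. Using
\[
\nabla z\cdot\nabla\big((z-A)\omega\big)=|\nabla G|^2-(z-A)^2|\nabla\sqrt\omega|^2,
\]
we compute
\[
\frac12E'=-D+\frac{\kappa^2}4\int_{\Omega\cap\{r>Y\la\}}\frac{e^vG^2}{r^2}+\frac12\int_\Omega F^2\Big(\frac{\omega_t}\omega-v_t\Big)-A\int_\Omega e^{v/2}\sqrt\omega\,v_tF.
\]
The first two terms sum to at most $-\theta D+CE$. Since $|\omega_t|/\omega\le C/(r+\la)$ and $v_t$ are bounded in $L^2(\Omega)$, the third is at most
\[
C\|F\|_4^2\le C\|F\|_2^{1/2}\|F\|_6^{3/2}\le\tfrac\theta2D+CE.
\]
By \eqref{vt} and \eqref{size}, the last is at most
\[
C\la^{\gamma-3}\big\|(r+\la)^{\frac54-\gamma}\big\|_{24/11}\|v_t\|_{8/3}\|F\|_6\le C\la^{-3/8}\|F\|_6\le\tfrac\theta2D+CE+C\la^{-3/4}.\qedhere
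\]
\end{proof}

\section{Stable collapse without symmetry}\label{s:col}

We follow the solution in steps, each of which shrinks $\la$ by a fixed factor. The centre $a$ is moved only between steps. Fix $L>0$ with $C_0e^{-\sigma_0L}\le\frac12e^{-\sigma L}$, and put
\[
c_0=M_0/m_*,\qquad\la_k=\la_0e^{-kL},\qquad t_0=0,\qquad a_0=x_0.
\]
Given $t_k$ and $a_k$, we take $a=a_k$ and solve
\[
\dot\la=-c,\qquad\la(t_k)=\la_k,
\]
until the time $t_{k+1}$ at which $\la=\la_{k+1}$. Here $c$ is given by \eqref{AE}; it is continuous in $t$ and locally Lipschitz in $\la$. At $t_{k+1}$ we choose a new centre $a_{k+1}$, and values at $t_{k+1}$ refer to the new centre. Set
\[
\ve(y,t)=\la^2w(a+\la y,t)-W(y),\qquad y\in\R^3.
\]

\begin{proposition}\label{p:boot}
If $\la_0$ is small, all steps can be carried out, with
\begin{equation}\label{steps}
\|\ve(t_k)\|_2\le\la_k^\sigma,\qquad|a_{k+1}-a_k|\le C_0e^L\la_k^\sigma\la_{k+1}.
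\end{equation}
For $0\le s\le t<T:=\lim t_k$ we have
\begin{gather}
\|\ve\|_2<\la^{3\sigma/4},\qquad\|w-W_{\la,a}\|_{L^p(\Omega)}<K_1,\qquad c>c_0/2,\label{boot}\\
E\le C,\quad\|\ve\|_2\le C\la^\sigma,\quad|c(t)-c(s)|\le C\la(s)^\alpha,\quad|c(0)-c_0|\le C\la_0^\alpha.\label{more}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{hyp}, $\|\ve(0)\|_2\le C\la_0^{1/2}$, and the first two inequalities in \eqref{boot} hold at $t=0$. Steps 1--3 below, applied at $t=0$, use only these two and give the third.

Assume that the construction has reached some time, that \eqref{steps} holds for the completed steps, and that \eqref{boot} holds so far with non-strict inequalities. We prove \eqref{more} and the strict inequalities, also just after a change of centre. This suffices: within a step $\|w\|_2\le C\la_{k+1}^{-1/2}$, so the solution persists by \eqref{uinf}, and the step ends because $c\ge c_0/2$. Note that
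\begin{equation}\label{time}
t-s\le2\la(s)/c_0,\qquad|a(t)-a(s)|\le C\la(s)^{1+\sigma}\qquad\text{for }s\le t.
\end{equation}

\emph{Step 1: the signal.} The function $h=v-\Gamma*w$ satisfies $\Delta h=\xi$ in $\Omega$ and $\|h\|_{L^2(\Omega)}\le C$. By interior $H^2$ estimates it is bounded in $C^{1/2}(B_{2d}(x_0))$. Since $\cN W=V$, we have
\[
\phi(x)-\cN\ve(y)=h(x)-h(a)=O(\la^{1/2}|y|^{1/2})\quad\text{for }r\le d.
\]
For $r>d$ we use \eqref{N}, $|\phi|\le C$ and $1\le(\la|y|/d)^{1/2}$. Altogether, on all of $\R^3$,
\begin{equation}\label{exp}
\begin{aligned}
|\mathbf 1_\Omega e^\phi-1|&\le C\big(\|\ve\|_2+\la^{1/2}\big)\jy,\\
|\mathbf 1_\Omega e^\phi-1-\cN\ve|&\le C\big(\|\ve\|_2^2+\la^{1/2}\big)\jy^2.
\end{aligned}
\end{equation}

\emph{Step 2: the density.} At $t=0$ we compare the minimizer $A$ with $c_0\la_0^{-3}e^{-v_0(x_0)}$. By \eqref{hyp} and \eqref{exp},
\[
E(0)\le C+C\la_0^{1/2}\int_{\R^3}U^2\jy^{9/2}\dd y\le C.
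\]
A change of centre multiplies $\omega$, and hence the minimum $E$, by at most $(1+C\la_k^\sigma)^\kappa$. The product of these factors is bounded. Lemma~\ref{l:E}, \eqref{time} and $\int\la^{-3/4}\dd t\le C\la_0^{1/4}$ now give $E\le C$, that is,
\begin{equation}\label{ut}
\int_\Omega\tilde u^2(r+\la)^{5/2}\le C.
\end{equation}

\emph{Step 3: the speed.} Fix $s$ and put $\varrho=\la(s)^{1/3}$. Let $\varphi$ be a standard cutoff function, equal to $1$ on $B_\varrho(a(s))$ and supported in $B_{2\varrho}(a(s))$. For $t\ge s$, \eqref{ut} gives $\int|\tilde u|\varphi\le C\varrho^{1/4}$. Using \eqref{size}, $|\phi|\le C(\la|y|)^\alpha$ and $\alpha<\frac1{12}$, we obtain
\[
\int_\Omega u(t)\varphi=m_*c(t)+O(\la(s)^\alpha).
\]
On the support of $\nabla\varphi$ we have $r\asymp\varrho$ and $Ae^v\le C\varrho^{-3}$. There, by \eqref{ut} and Lemma~\ref{l:phi}, the $L^2$ norms of $u$ and $\nabla v$ are at most $C\varrho^{-3/2}$ and $C\varrho^{1/2}$, respectively. Thus
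\[
\Big|\frac{\mathrm d}{\mathrm dt}\int_\Omega u\varphi\Big|=\Big|\int_\Omega u(\Delta\varphi+\nabla v\cdot\nabla\varphi)\Big|\le C\varrho^{-2}.
\]
With \eqref{time} this gives $|c(t)-c(s)|\le C\la(s)^\alpha$. For $s=0$, \eqref{hyp} gives $\int u_0\varphi=M_0+O(\la_0^{1/2})$, so $|c(0)-c_0|\le C\la_0^\alpha$. In particular $c>c_0/2$.

\emph{Step 4: contraction.} Within a step, \eqref{prof} and \eqref{size} give
\begin{equation}\label{et}
\partial_t(w-W_{\la,a})=c\la^{-3}U(y)(\mathbf 1_\Omega e^\phi-1)+\mathbf 1_\Omega(\tilde u-w)\quad\text{in }\R^3.
\end{equation}
In the time $\tau=\ln(\la_k/\la)\in[0,L]$ this means that $\ve$ is a mild solution of $\ve_\tau=\cL\ve+\mathcal R$, where
\[
\mathcal R=U(\mathbf 1_\Omega e^\phi-1-\cN\ve)+\frac{\la^3}c\mathbf 1_\Omega(\tilde u-w).
\]
By \eqref{ut}, $\|\tilde u\|_{L^2(\Omega)}\le C\la^{-5/4}$. Together with \eqref{exp} and \eqref{boot} this yields
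\[
\|\mathcal R\|_{L^2(\mathrm dy)}\le C\big(\|\ve\|_2^2+\la^{1/4}\big)\le C\la_k^{3\sigma/2}.
\]
Proposition~\ref{p:lin} and Duhamel's formula provide $b\in\R^3$ with $|b|\le C_0\la_k^\sigma$ and
\[
\|\ve-e^\tau b\cdot\nabla W\|_2\le C_0e^{-\sigma_0\tau}\la_k^\sigma+C\la_k^{3\sigma/2}.
\]
Hence $\|\ve\|_2\le C\la^\sigma<\la^{3\sigma/4}$. When $\tau=L$ is reached, Taylor's formula and the choice of $L$ give
\[
\|W+\ve-W(\cdot+e^Lb)\|_2\le\tfrac12\la_{k+1}^\sigma+C\la_k^{3\sigma/2}\le\la_{k+1}^\sigma.
\]
So $a_{k+1}:=a_k-\la_{k+1}e^Lb$ continues \eqref{steps}.

\emph{Step 5: the $L^p$ bound.} By \eqref{exp} and Step 4, the first term on the right of \eqref{et} has $L^p$ norm at most $C\la^{-1-\alpha+\sigma}=C\la^{\alpha-1}$. H\"older's inequality and \eqref{ut} give $\|\tilde u\|_p\le C\la^{-3/4-\alpha}$, and $\|w\|_p\le C\la^{-\alpha}$. Both are at most $C\la^{\alpha-1}$. A change of centre alters $W_{\la,a}$ in $L^p$ by at most $C\la_k^{\sigma-\alpha}=C\la_k^\alpha$. Integrating and summing,
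\[
\|w-W_{\la,a}\|_{L^p(\Omega)}\le K_1-1+C\la_0^\alpha<K_1,
\]
also just after a change of centre. Steps 2 and 3 therefore apply to the new centre as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By \eqref{time}, $T\le2\la_0/c_0$. Since $\|w(t)\|_2\asymp\la^{-1/2}\to\infty$, we have $T=\Tm$. By \eqref{more} and \eqref{time}, $c(t)\to c_\infty=c_0+O(\la_0^\alpha)$ and $a(t)\to x_T$, with $|a-x_T|\le C\la^{1+\sigma}$. Put $M=m_*c_\infty$. Then $\la\sim M(T-t)/m_*$, and the claimed limits as $\la_0\to0$ follow. Lemma~\ref{l:phi} gives the formula for $v$.

By \eqref{more}, \eqref{exp} and \eqref{ut},
\[
\|\ve\|_2+\|\la^3u(a+\la\,\cdot)-cU\|_2\le C\la^\sigma.
\]
Translations and dilations are strongly continuous on $L^2(\R^3)$, so (b) of Definition~\ref{def} holds.

The function $z=ue^{-v}$ solves $z_t=\Delta z+\nabla v\cdot\nabla z+(v-\xi)z$ with $\partial_\nu z=0$. By \eqref{xi}, $v-\xi\le\|v\|_\infty+\|\xi_0\|_\infty$, which is integrable over $(0,T)$. So $z$ is bounded, and $u$ is bounded away from $x_T$. Next, $Ae^v\rightharpoonup M\delta_{x_T}$ by \eqref{size}, and $\tilde u$ is bounded in $L^q(\Omega)$ for $1<q<12/11$ by \eqref{ut}. For $\varphi\in C_c^\infty(\Omega\setminus\{x_T\})$ the derivative of $\int u\varphi$ is bounded, since $\nabla v$ is bounded in $L^2$. Hence $\tilde u(t)$ has a unique weak limit $u_T$ in $L^q$, which proves (a).
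\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
Let $(u_0,v_0,w_0)$ be given, and take $M_0<m$ small. Let $\varphi$ be a cutoff function that equals $1$ near $x_0$ and has small support in $\Omega$. Put
\[
f=\frac{M_0}{m_*\la_0^3}U\Big(\frac{\cdot-x_0}{\la_0}\Big),\qquad g=\varphi W_{\la_0,x_0},\qquad h=(1-\Delta)^{-1}g,
\]
with Neumann conditions. Since $W\le\gamma|y|^{-2}$, the norms $\|g\|_q$ and $\|h\|_{W^{2,q}}$ are small, uniformly in $\la_0$. So the datum
\[
\Big(\big(1-m^{-1}\|f\|_{L^1(\Omega)}\big)u_0+f,\ v_0+h,\ w_0+g\Big)
\]
satisfies \eqref{data}, has mass $m$, and is $\eta$-close to the given one. As $\Delta h+g=h$ and $W^{2,q}\subset L^3$, it satisfies \eqref{hyp} with some $K$ independent of $\la_0$. Nearby data satisfy \eqref{hyp} with $K+1$. Theorem~\ref{t:main} applies once $\la_0$ is small.
\end{proof}

\section{Radial blowup enforced by low energy}\label{s:en}

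From now on $\Omega=B_R\subset\R^n$ with $n\in\{3,4\}$, the solution is radial, and $r=|x|$. We put
\[
S=\int_0^ru\rho^{n-1}\dd\rho,\qquad Z=-rv_r,\qquad Z_w=r^{2-n}\int_0^rw\rho^{n-1}\dd\rho.
\]
The first equation of \eqref{sys} becomes
\begin{equation}\label{flux}
S_t=r^{n-1}u_r+r^{n-2}uZ.
\end{equation}
Integrating this identity in time yields a universal bound for $\int u\dd t$.

\begin{lemma}\label{l:univ}
Let $0<t_0<\Tm$ and $\int_\Omega(u_0+v_0+w_0)\le\tilde m$. There is $C=C(R,\tilde m,t_0)$ such that for $t_0\le t<\Tm$ with $t\le t_0+1$,
\begin{equation}\label{univ}
|Z-Z_w|\le Cr^{4-n},\qquad Z\le Z_w+Cr^2,\qquad P(r,t):=r^2\int_{t_0}^tu(r,s)\dd s\le C.
\end{equation}
\end{lemma}

\begin{proof}
For $t\ge t_0$ we have $\|e^{t\Delta}\xi_0\|_\infty\le C(\|v_0\|_1+\|w_0\|_1)$. So \eqref{xi} gives $\xi\ge-C$ and
\[
\int_{B_r}|\xi|\le Cr^n+C\int_0^\infty e^{-s}\min\{1,r^n(1+s^{-n/2})\}\dd s\le Cr^2.
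\]
Since $Z=Z_w-r^{2-n}\int_0^r\xi\rho^{n-1}\dd\rho$, the first two bounds follow. By \eqref{flux},
\begin{equation}\label{P}
rP_r=2P-\int_{t_0}^tZP_s\dd s+r^{4-n}\big(S(r,t)-S(r,t_0)\big).
\end{equation}
Here $P_s\ge0$ and $Z\ge-C$, so $rP_r\le C_1(P+1)$. Consequently
\[
P(\rho,t)+1\ge2^{-C_1}\big(P(r,t)+1\big)\quad\text{for }\rho\in[r/2,r].
\]
The third equation of \eqref{sys} gives $w\ge e^{-1}r^{-2}P$. Hence $Z\ge c_1P-C$ for some $c_1>0$. Inserting this into \eqref{P}, we get
\[
rP_r\le C(P+1)-\tfrac12c_1P^2.
\]
As $P(0,t)=0$, the function $P(\cdot,t)$ cannot exceed the positive zero of the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
Suppose that $\Tm>2$, and apply Lemma~\ref{l:univ} with $t_0=1$. We claim that
\begin{equation}\label{uv}
\int_1^2\!\!\int_\Omega uv\le C(R,\tilde m).
\end{equation}
Since $\cF(0)\ge\cF(t)\ge-|\Omega|/e-\int_\Omega uv$, this gives the criterion.

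Let $t\in[1,2]$. As $|Z|\le C$ for $r\ge R/2$ and $\|v\|_1\le C$, we have $v(R,t)\le C$. By \eqref{univ} and an integration by parts,
\[
v(r)\le C+\int_r^RZ_w\frac{\dd\rho}\rho\le C+\frac1{n-2}\Big(Z(r)+\int_r^Rw\rho\dd\rho\Big).
\]
It follows that
\[
\int_0^Ruvr^{n-1}\dd r\le C+\frac1{n-2}\Big(\int_0^RuZr^{n-1}\dd r+\int_0^RwS\rho\dd\rho\Big).
\]
By \eqref{flux},
\[
\frac{\mathrm d}{\mathrm dt}\int_0^Rur^{n+1}\dd r\le2nS(R)-2\int_0^RuZr^{n-1}\dd r,
\]
so the first integral in parentheses has a time integral bounded from above. For the second we use $w(\cdot,t)\le ew(\cdot,2)$ and $\int_1^2S(\rho,t)\dd t\le C\rho^{n-2}$, which follows from \eqref{univ}. Its time integral is thus at most $C\|w(2)\|_1$. This proves \eqref{uv}.

To find data of low energy, take
\[
w_0=\frac\beta{r^2+\la^2},\qquad v_0=(1-\Delta)^{-1}w_0,\qquad u_0=\frac{me^{v_0}}{\int_\Omega e^{v_0}}.
\]
For fixed $\beta$ and $\la\to0$, $w_0$ is bounded in $L^q$ for all $q<n/2$. Hence $v_0$ is bounded in $H^1\cap L^n$, and
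\[
\cF(0)=-m\ln\int_\Omega e^{v_0}+O(1).
\]
For $r\ge2\la$ we have $-rv_{0r}\ge c_2\beta-Cr$, where $c_2>0$ depends only on $n$. With $\beta=n/c_2$ we get $e^{v_0}\ge r^{-n}/C$ for $r\ge2\la$. Thus $\cF(0)\to-\infty$, while the $L^1$ norms stay bounded.
\end{proof}

\section{Classification of radial blowup}\label{s:cl}

Let $n=3$ and $T=\Tm<\infty$. Constants may now depend on the solution. Fix $t_0\in(0,T)$ with $T-t_0<1$, and consider only $t\ge t_0$. Lemma~\ref{l:univ} gives
\begin{equation}\label{rb}
w\le Cr^{-2},\qquad Z=Z_w+O(r),\qquad|Z|\le C.
\end{equation}
The function $\hat w=e^{t-T}w$ increases in time, since $\hat w_t=e^{t-T}u$. For $t_1<t_2$ put $g=\hat w(\cdot,t_2)-\hat w(\cdot,t_1)$. Then \eqref{flux} yields
\begin{equation}\label{g}
g_r=-\frac1r\int_{t_1}^{t_2}Z\hat w_t\dd t+O\Big(r^{-2}\sup_{t\le t_2}S(r,t)\Big).
\end{equation}
We define the decreasing scale $\la(t)=(2\hat w(0,t))^{-1/2}$.

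\subsection{The profile of the producers}

\begin{lemma}\label{l:w}
We have $\la\le C(T-t)$ and $\|u(t)\|_\infty\le C\la^{-3}$. As $t\nearrow T$, $\la^2w(\la\,\cdot,t)\to W$ locally uniformly and in $L^2(\R^3)$.
\end{lemma}

\begin{proof}
Let $\Lambda(t)=\|\hat w(t)\|_\infty$. By \eqref{rb}, $\|w\|_2^2\le C\Lambda^{1/2}$. So \eqref{uinf} gives $\sup_{s\le t}\|u(s)\|_\infty\le C\Lambda(t)^{3/2}$. Therefore $\Lambda\to\infty$ and $\Lambda'\le C\Lambda^{3/2}$, whence $\Lambda^{-1/2}\le C(T-t)$.

The error in \eqref{g} is at most $C\min\{r\Lambda(t_2)^{3/2},r^{-2}\}$, and its integral in $r$ is at most $C\Lambda(t_2)^{1/2}$. Since $Z\ge-Cr$, Gronwall's lemma gives
\begin{equation}\label{g0}
0\le g(r)\le C\big(g(0)+\Lambda(t_2)^{1/2}\big).
\end{equation}
Taking $t_1=t_0$ shows that $\Lambda\asymp\la^{-2}$, and the first two claims follow.

For small $\ell>0$ we define
\[
f_\ell(y,s)=\ell^2\big(\hat w(\ell y,t)-\hat w(\ell y,t_0)\big),\qquad\text{where }\la(t)=\ell/\sqrt s,
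\]
and $f_\ell=0$ for $s\le\ell^2/\la(t_0)^2$. As $\ell\to0$, the following statements hold uniformly on bounded subsets of $[0,\infty)^2$. First, $f_\ell(0,s)=s/2+o(1)$. Second, by \eqref{g0},
\[
0\le f_\ell(y,s_2)-f_\ell(y,s_1)\le C(s_2-s_1)+o(1)\quad\text{for }s_1<s_2.
\]
Third, by \eqref{g} and \eqref{rb},
\[
\partial_yf_\ell(y,s)=-\int_0^s\Theta[f_\ell]\,\partial_sf_\ell\dd s'+o(1),\qquad\Theta[f]:=y^{-2}\int_0^yf\rho^2\dd\rho.
\]
Here the error in \eqref{g} contributes $O(\ell ys^{3/2})$. The factor $e^{T-t}$ in $Z_w$ is negligible, because it tends to $1$ for $s$ bounded away from zero, while $f_\ell\le Cs+o(1)$.

Along subsequences, $f_\ell$ thus converges locally uniformly to a locally Lipschitz function $f\ge0$ with $f(\cdot,0)=0$. By monotonicity in $s$, the Stieltjes integrals converge as well. So $f_s=\frac12-\int_0^y\Theta[f]f_s\dd y'$ almost everywhere, that is,
\[
f_s=\frac12\exp\Big(-\int_0^y\Theta[f]\dd y'\Big).
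\]
For each $Y>0$ this is an ordinary differential equation in $C^0([0,Y])$, Lipschitz on nonnegative functions. By \eqref{prof}, its solution is $f=sW(\sqrt s\,y)$. Taking $s=1$ gives local uniform convergence, and \eqref{rb} gives convergence in $L^2$.
\end{proof}

\begin{lemma}\label{l:Z}
There are $Y,r_0>0$ such that $Z\ge5$ for $Y\la(t)\le r\le r_0$. We have $Z\to\gamma$ as $r\to0$ and $r/\la(t)\to\infty$. For each $\eta>0$ and $r=\eta\sqrt{T-t_1}$,
\begin{equation}\label{avg}
4\pi\int_{t_1}^Te^{t-T}S(r,t)\dd t=(m_*+o(1))\la(t_1)+O(r^2)\quad\text{as }t_1\nearrow T,
\end{equation}
where the constant in $O(r^2)$ does not depend on $\eta$.
\end{lemma}

\begin{proof}
Fix $Y>0$ and let $r\ge Y\la(t)$ be small. Choose $t'\le t$ with $Y\la(t')=r$. By monotonicity and Lemma~\ref{l:w},
\[
Z_w(r,t)\ge\frac1r\int_0^r\hat w(\rho,t')\rho^2\dd\rho\to\zeta(Y)\quad\text{as }r\to0.
\]
This proves the first claim and the lower bound in the second.

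For $Y\la(t_1)\le r\le r_0$, \eqref{g} now gives $r(r^2g)_r\le-3r^2g+Cr$. Also $r^2g\le C$ everywhere. Letting $t_2\nearrow T$, we obtain
\begin{equation}\label{Q}
Q(r):=r^2\big(\hat w(r,T)-\hat w(r,t_1)\big)\le C(\la(t_1)/r)^3+Cr\quad\text{for }0<r\le r_0.
\end{equation}
Take $\la(t_1)=r/Y'$, let $r\to0$ and then $Y'\to\infty$. Lemma~\ref{l:w} shows that $r^2\hat w(r,T)\to\gamma$. This gives the upper bound in the second claim.

It also shows that $Q(\la(t_1)y)\to\gamma-y^2W(y)$ boundedly for $y>0$, as $t_1\nearrow T$. The left-hand side of \eqref{avg} equals $4\pi\int_0^rQ\dd\rho$. Moreover $r/\la(t_1)\to\infty$, and by \eqref{zeta}
\[
\int_0^\infty(\gamma-y^2W)\dd y=\int_0^\infty\rho^2U\dd\rho=\frac{m_*}{4\pi}.
\]
Using \eqref{Q} for the tail, we obtain \eqref{avg}.
\end{proof}

\subsection{The collapsing mass}

By \eqref{flux}, the bounded function $S$ is nondecreasing in $r$ and solves
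\begin{equation}\label{S}
S_t=S_{rr}+\frac{Z-2}rS_r,\qquad S(R,t)=\frac m{4\pi}.
\end{equation}
Since $Z$ is bounded, parabolic $L^q$ estimates and scaling give $S_r\le C/r$ near $T$, that is, $u\le Cr^{-3}$. They also show that $S$ extends continuously to $(0,R]\times\{T\}$, and that the rescalings of $S$ used below are locally precompact together with their first spatial derivatives. Put $M=4\pi\lim_{r\to0}S(r,T)$. Then (a) of Definition~\ref{def} holds with $x_T=0$.

\begin{lemma}\label{l:M}
We have $M>0$ and $\la(t)\sim M(T-t)/m_*$. Moreover, as $\varrho\to0$,
\begin{equation}\label{flat}
4\pi S(\varrho r,T+\varrho^2t)\to M\quad\text{locally uniformly in }(0,\infty)\times(-\infty,0].
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar S$ be a subsequential limit of the left-hand side of \eqref{flat}. By Lemmas~\ref{l:w} and~\ref{l:Z}, $\bar S$ solves the equation in \eqref{S} with $Z=\gamma$, and $\bar S(\cdot,0)=M$. The function $q=\bar S_r/r$ satisfies
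\[
0\le q\le C_1r^{-2},\qquad q_t=q_{rr}+\frac\gamma rq_r.
\]
As $\gamma>6$, the function $C_1(r^2+t-t_*)^{-1}+\epsilon(1+r^{-3})$ is a supersolution for $t>t_*$ and $\epsilon>0$. It dominates $q$ at $t=t_*$ and near $r=0$ and $r=\infty$, hence everywhere. Letting $\epsilon\to0$ and $t_*\to-\infty$ gives $q=0$. So $\bar S\equiv M$, which is \eqref{flat}. Inserting this into \eqref{avg} and letting $\eta\to0$, we get $m_*\la(t)/(T-t)\to M$.

It remains to show that $M>0$. Choose $C_2$ with $Y\la(t)\le C_2(T-t)$, and then $t_1$ with $2C_2\sqrt{T-t_1}\le\frac12$ and $C_2(T-t_1)<r_0$. In the region $C_2(T-t)<r<r_0$, $t_1<t<T$, consider
\[
\psi=1-\frac{C_2(T-t)}r-2C_2\big(\sqrt{T-t_1}-\sqrt{T-t}\big).
\]
There $Z\ge5$, so
\[
\psi_t-\psi_{rr}-\frac{Z-2}r\psi_r\le C_2\Big(\frac1r-\frac1{\sqrt{T-t}}-\frac{T-t}{r^3}\Big)\le0,
\]
as one sees by distinguishing $r^2\le T-t$ and $r^2>T-t$. On the inner boundary $\psi\le0$. On the rest of the parabolic boundary $\psi\le1$, while $S\ge\eta$ there for some $\eta>0$ by the strong maximum principle. Hence $S\ge\eta\psi$, and $S(r,T)\ge\eta/2$ for $0<r<r_0$.
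\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}]
In view of Lemmas~\ref{l:w} and~\ref{l:M}, only the convergence of $u$ in (b) is left. Let $t_j\nearrow T$, $\la_j=\la(t_j)$ and $\varrho_j^2=T-t_j$. Let $\bar S$ be a subsequential limit of $4\pi S(\la_jy,t_j+\la_j^2s)$ for $y>0$ and $s\le0$. By Lemmas~\ref{l:w} and~\ref{l:M},
\begin{equation}\label{Sbar}
\bar S_s=\bar S_{yy}+\frac{\zeta(y)-2}y\bar S_y,\qquad0\le\bar S\le\min\{M,Cy^3\}.
\end{equation}

For a lower bound, fix $\eta>0$ and put $\ell_j=Y\la(t_j-\varrho_j^2)\le C\la_j$. In the region $\ell_j<r<\eta\varrho_j$, $t_j-\varrho_j^2<t\le t_j$, we have $Z\ge5$. Therefore
\[
\psi=1-\frac{\ell_j}r-\Big(2-\frac{r^2}{\eta^2\varrho_j^2}\Big)\exp\Big(-\frac{t-t_j+\varrho_j^2}{\eta^2\varrho_j^2}\Big)
\]
is a subsolution of the equation in \eqref{S}. It is at most $1$, and it is nonpositive at $r=\ell_j$ and at the initial time. By \eqref{flat} and comparison, $4\pi S\ge(M-o(1))\psi$ in this region. Letting $j\to\infty$ and then $\eta\to0$ gives $\bar S\ge M(1-C/y)$.

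The function $S_*(y)=(4\pi M/m_*)\int_0^yU\rho^2\dd\rho$ is a stationary solution of \eqref{Sbar}. The difference $\bar S-S_*$ tends to zero as $y\to0$ and as $y\to\infty$, uniformly in $s$. If it were not identically zero, a limit of its time translates would attain a nonzero extremum at some $y>0$ and $s=0$. This contradicts the strong maximum principle. Thus $\bar S=S_*$.

The spatial derivatives converge too, so $\la_j^3u(\la_jy,t_j)\to(M/m_*)U(y)$ for $y\ne0$. These functions are bounded by $C\jy^{-3}$, and hence they converge in $L^2(\R^3)$. Since $\la\sim M(T-t)/m_*$, the proof is complete.
\end{proof}

\end{document}
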